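\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\KL}{\mathrm{KL}}

\title{\bf Sampling from Log-Concave Densities over Packing Polytopes\\ in Input-Sparsity Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sampling from a log-concave density $\pi\propto e^{-f}$ on a packing polytope $K=\{\theta\in\R^d_{\ge0}:A\theta\le b\}$, where $A\in\R^{m\times d}$ is any nonnegative matrix. If $f$ is $O(1)$-Lipschitz and $K$ has radius $O(1)$, the Dikin walk of Mangoubi and Vishnoi takes about $md$ steps from a warm start, and each step costs about $\nnz(A)+d^2$ operations. We give an algorithm whose \emph{entire run} costs $\tilde O(\nnz(A))$ operations and $\tilde O(d)$ evaluations of $f$. It needs no warm start, rounding or linear solver, and its dependence on the accuracy is polylogarithmic. The algorithm is a Markov chain that raises one coordinate until a constraint becomes tight and then lowers a coordinate chosen from that constraint. Using optimal transport, we prove that this move contracts relative entropy by the sharp factor $1-1/d$ on every down-closed convex body. It also follows that $\tilde\Theta(d)$ membership queries are necessary and sufficient to sample from a down-closed or unconditional convex body, whereas general convex bodies require nearly $d^2$.
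\end{abstract}

\tableofcontents

\section{Introduction}

We study the following problem. The input is a packing polytope
\[
K:=\{\theta\in\R^d:\ \theta\ge0,\ A\theta\le b\},\qquad A\in\R_{\ge0}^{m\times d},\quad b\in\R^m_{>0},
\]
and a value oracle for a convex function $f:K\to\R$. The goal is to draw a point from $\pi(\theta)\propto e^{-f(\theta)}$ on $K$. Packing polytopes are the feasible sets of resource allocation problems. They include the simplex, the hypercube, the substochastic matrices, and the linear relaxations of knapsack, matching and independent set problems. Covering constraints inside a box give a packing polytope after a reflection. The input has size $\nnz(A)$, the number of non-zero entries of $A$.

The known samplers for this problem treat $K$ as a general polytope or convex body. One line of work is built on barrier functions, starting with the Dikin walk \cite{KN,LLV,CK}. Mangoubi and Vishnoi \cite{MV23} gave a version for $L$-Lipschitz $f$ that mixes in $\tilde O(md+dL^2R^2)$ steps from a warm start, where $R$ is the radius of a ball containing $K$. In \cite{MV24} they lowered the cost of a step to $\tilde O(\nnz(A)+d^2+T_f)$, where $T_f$ is the cost of evaluating $f$. For $f\equiv0$, Gu, Shi, Tian and Yang \cite{GSTY} recently obtained $\tilde O(m)$ iterations of cost $O(md^{\omega-1})$ each, with $\omega$ the exponent of matrix multiplication.

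A second line of work uses only membership queries. A convex body can be rounded with $\tilde O(d^3)$ queries \cite{LPST}, and then sampled from a cold start with $\tilde O(d^{2.5})$ queries \cite{KV}. Vempala \cite{Vem} showed that nearly $d^2$ queries are needed to sample from a general body.

The paper \cite{MV24} ends with two questions. Can the $d^2$ term be removed? Can the total cost of sampling be brought down to that of linear programming? Packing polytopes set a demanding standard for the second question. Linear programs over them can be solved to relative error $\eps$ in time $\tilde O(\nnz(A)/\eps)$ \cite{AO}, while every sampler above is slower than $\nnz(A)$ by a power of the dimension.

\textbf{Our contributions.}
We answer both questions affirmatively for all packing polytopes. Our algorithm samples from $\pi$ in $\tilde O((1+L^2R^2)(\nnz(A)+dT_f))$ operations from a cold start (Theorem \ref{thm_main}). For the uniform distribution this is $\tilde O(\nnz(A))$, the time needed to read the input up to logarithmic factors. The proof rests on a sharp entropy inequality that holds for every down-closed convex body (Theorem \ref{thm_exchange}). The same inequality determines the membership query complexity of sampling from such bodies (Theorem \ref{thm_oracle}) and gives faster volume algorithms (Corollary \ref{cor_volume}). Our results do not cover constraint matrices with entries of both signs.

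The closest earlier argument is due to Wang \cite{Wang}, who proved entropy contraction by a factor $1-1/n$ for the promotion chain on linear extensions of an $n$-element poset. He bounds the diagonal Hessian entries of an optimal transport potential along coordinate paths in the order polytope. We take this idea from his work. A packing polytope has no such paths, since a constraint may involve many variables with arbitrary coefficients. What is new here is the randomized exchange at the boundary that replaces them, the treatment of a general Lipschitz $f$, and the fast implementations. Transport maps were used earlier to analyze Gibbs samplers for smooth, strongly log-concave targets \cite{ALZ}. Passing a move to the variable that blocks it is the principle of event-chain Monte Carlo \cite{BKW}. Section \ref{sec_overview} explains our argument informally.

\section{Main result}

We count operations on real numbers, including exponentials, logarithms and uniform random draws. We call $f$ \emph{$L$-Lipschitz} if $|f(x)-f(y)|\le L\|x-y\|_1$ on $K$. This is weaker than the Euclidean condition used in \cite{MV24}.

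\begin{theorem}[Main result]\label{thm_main}
Algorithm \ref{alg} takes as input 1) numbers $L,R>0$ and $\delta\in(0,\frac12]$, 2) a packing polytope $K=\{\theta\ge0:A\theta\le b\}$ that lies in a Euclidean ball of radius $R$, and 3) a value oracle for an $L$-Lipschitz convex function $f:K\to\R$. Its output is within total variation distance $\delta$ of $\pi\propto e^{-f}$. With $\Lambda:=\log(d(2+LR)/\delta)$, its expected number of operations is
\[
O\Big((1+L^2R^2)\,\big(\nnz(A)\,\Lambda^3+d\,T_f\,\Lambda\big)\Big).
\]
In particular, the uniform distribution on any bounded packing polytope can be sampled in $O(\nnz(A)\log^3(d/\delta))$ expected operations.
\end{theorem}

\noindent
The last sentence follows by taking $f\equiv0$ and $L=1/R$. That bound does not depend on the magnitudes of the entries of $A$ and $b$. If $m$ and $\nnz(A)$ are $O(d)$, it is $\tilde O(d)$, compared with $\tilde O(d^4)$ in \cite{MV24} and $\tilde O(d^{1+\omega})$ in \cite{GSTY}; see Table \ref{table}.

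\begin{table}[h]
\centering\small
\begin{tabular}{llll}
\hline
Algorithm & Target & Assumption & Operations, up to logarithms\\
\hline
Dikin walk \cite{MV24} & Lipschitz $f$ & warm start & $(md+dL^2R^2)(\nnz(A)+d^2+T_f)$\\
Gu et al.\ \cite{GSTY} & uniform & & $m^2d^{\omega-1}$\\
Gaussian cooling \cite{KV} & uniform & near-isotropic & $d^{2.5}\,\nnz(A)$\\
This paper & Lipschitz $f$ & packing & $(1+L^2R^2)(\nnz(A)+dT_f)$\\
This paper & uniform & packing & $\nnz(A)$\\
\hline
\end{tabular}
\caption{The cost of one sample. The earlier algorithms also apply to general polytopes.}\label{table}
\end{table}

The mixing bound behind Theorem \ref{thm_main} is not specific to polytopes. A convex body $K\subset\R^d_{\ge0}$ is \emph{down-closed} if $0\le y\le\theta$ and $\theta\in K$ imply $y\in K$. Write $n(z)$ for the outer unit normal at $z\in\partial K$. The \emph{exchange step} from $\theta\in K$ is the following move.
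\begin{enumerate}
\item Pick $j\in[d]$ uniformly, and raise $\theta_j$ as far as $K$ allows. Call the resulting point $z$.
\item Pick $l\in[d]$ with probability $n_l(z)z_l/\langle n(z),z\rangle$, and replace $z_l$ by a uniform point of $[0,z_l]$.
\end{enumerate}
In a packing polytope, $l$ is picked in proportion to its share $A_{il}z_l/b_i$ of the constraint $i$ that became tight.

\begin{theorem}[Entropy contraction]\label{thm_exchange}
Let $\pi$ be the uniform distribution on a down-closed convex body in $\R^d$, and let $P$ be the exchange step. For every distribution $\rho$ with $\KL(\rho\|\pi)<\infty$,
\[
\KL(\rho P\,\|\,\pi)\le\Big(1-\frac1d\Big)\KL(\rho\,\|\,\pi).
\]
\end{theorem}

\noindent
The factor cannot be improved. On the unit cube, let $\rho$ be uniform on $\{\theta_1\le t\}$. Then $\rho P=(1-\frac1d)\rho+\frac1d\pi$, and the ratio of the two entropies tends to $1-\frac1d$ as $t\to0$.

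For a down-closed body put $u_j:=\max\{t:te_j\in K\}$. By convexity and down-closedness,
\begin{equation}\label{eq_boxes}
\textstyle\prod_j[0,u_j/d]\ \subseteq\ \mathrm{conv}(0,u_1e_1,\dots,u_de_d)\ \subseteq\ K\ \subseteq\ \prod_j[0,u_j].
\end{equation}

\begin{theorem}[Membership queries]\label{thm_oracle}
Let $K$ be a down-closed convex body, given by a membership oracle and numbers $r,R>0$ with $r\le u_j\le R$ for all $j$. For $\delta\in(0,\frac12]$, one can sample within total variation distance $\delta$ of the uniform distribution on $K$ with
\[
O\big(d\log^3(d/\delta)+d\log\log(4R/r)\big)
\]
queries. For $\delta=\frac14$ and $R/r=10$, every algorithm needs $\Omega(d)$ queries.
\end{theorem}

\noindent
A body is \emph{unconditional} if it is invariant under sign changes of the coordinates. Its part in the nonnegative orthant is down-closed, so Theorem \ref{thm_oracle} applies to it after attaching random signs.

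\begin{corollary}[Volume]\label{cor_volume}
With probability at least $\frac34$, the volume of a bounded packing polytope can be estimated to relative error $\eps$ in $\tilde O(d\cdot\nnz(A)/\eps^2)$ expected operations. For a body as in Theorem \ref{thm_oracle}, $\tilde O(d^2/\eps^2)$ membership queries suffice.
\end{corollary}

\noindent
The corresponding bound for general convex bodies is $\tilde O(d^3/\eps^2)$ queries \cite{LPST}. Theorem \ref{thm_oracle} and Corollary \ref{cor_volume} are proved in the appendices.

\section{Algorithm}

We state the algorithm for any down-closed convex body. For a packing polytope,
\[
u_j=\min_{i:A_{ij}>0}\frac{b_i}{A_{ij}},\qquad \max\{t:\theta+te_j\in K\}=\min_{i:A_{ij}>0}\frac{(b-A\theta)_i}{A_{ij}},
\]
and $n(z)$ is proportional to a row of $A$ that attains the second minimum.

\medskip
\begin{algorithm}[H]
\caption{Exchange walk}\label{alg}
\KwIn{A down-closed convex body $K$ and a value oracle for $f$}
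\textbf{Hyperparameters:} $\eta>0$; $T\in\mathbb N$\;
Draw $\theta$ uniformly from $\prod_j[0,u_j/d]$\;
\For{$T$ steps}{
Draw $j\in[d]$ and $p\in\{0,1\}$ uniformly\;
Set $s=\max\{t:\theta+te_j\in K\}$ and $z=\theta+se_j$\;
Let $k$ be the integer with $k\equiv p\pmod 2$ and $(k-1)\eta\le s<(k+1)\eta$\;
\Repeat{a coin with bias $e^{f(\theta)-f(y)-2}$ shows heads}{
\eIf{$k=0$}{
Draw $l\in[d]$ with probability proportional to $n_l(z)\min(z_l,\eta)$\;
Draw $t$ uniformly from $[0,\min(z_l,\eta)]$\;
}{
Set $l=j$ and draw $t$ uniformly from $[(k-1)\eta,\ \min((k+1)\eta,z_j)]$\;
}
Set $y=z-te_l$\;
}
Set $\theta=y$\;
}
\KwOut{$\theta$}
\end{algorithm}
\medskip

In Theorem \ref{thm_main} we use
\[
\eta=\frac1L,\qquad \kappa=2+64L^2R^2,\qquad H=1+d\log d+2LR\sqrt d,\qquad T=\big\lceil4d\kappa\log(H/\delta^2)\big\rceil .
\]
Every proposal lies in $K$ and satisfies $\|y-\theta\|_1\le2\eta$. Hence the bias of the coin lies in $[e^{-4},1]$. The inner loop is therefore exact rejection sampling from the proposal law reweighted by $e^{-f(y)}$, and it ends after $O(1)$ expected trials.

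\section{Overview of proof of main result}\label{sec_overview}

To run in time $\tilde O(\nnz(A))$, a sampler can afford to change each coordinate only polylogarithmically often. We therefore look for a chain that changes $O(1)$ coordinates per step and mixes in $\tilde O(d)$ steps.

\paragraph{Why resampling one coordinate is not enough.}
The obvious candidate is the Gibbs sampler. Consider the polytope $\{(x,y)\in\R^{n}_{\ge0}\times\R^n_{\ge0}:x_i+y_j\le1\ \forall i,j\}$. Under the uniform distribution, $\max_ix_i$ fluctuates on the scale $n^{-1/2}$. A Gibbs step changes it with probability about $1/n$, and then only by about $1/n$. About $n^2$ steps are therefore needed. An exchange step moves $\max_ix_i$ by about $1/n$ with constant probability, because it raises a coordinate to the boundary and often lowers the one that blocked it.

\paragraph{The exchange step as conditional resampling.}
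Take $f\equiv0$. Describe a pair $(\theta,j)$ by the boundary point $z$ above $\theta$ in direction $e_j$, the index $j$, and the depth $s=z_j-\theta_j$. In these variables Lebesgue measure becomes $n_j(z)\,ds\,d\sigma(z)$ on $0\le s\le z_j$, where $\sigma$ is surface measure. The exchange step keeps $z$ and resamples $(j,s)$ from its conditional law. It thus preserves $\pi$. Moreover, if $G(\theta,j)\ge0$ has conditional mean at most one given $z$, then the step lowers the relative entropy by at least the mean of $\log G$ under the current law (Lemma \ref{lem_test}).

\paragraph{Choosing the test function.}
Let $\nabla\varphi$ be the optimal transport map from the current law $\rho$ to $\pi$, and take $G=\partial_{jj}\varphi$. By Hadamard's inequality,
\[
\textstyle\sum_j\log\partial_{jj}\varphi\ \ge\ \log\det\nabla^2\varphi\ =\ \log(\rho/\pi).
\]
So $\log G$ has mean at least $\KL(\rho\|\pi)/d$. The segment below $z$ in direction $e_j$ ends on the hyperplane $\theta_j=0$, and $\partial_j\varphi\ge0$ there. Hence the integral of $\partial_{jj}\varphi$ over the segment is at most $\partial_j\varphi(z)$, and
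\[
\E[G\mid z]\le\frac{\langle n(z),\nabla\varphi(z)\rangle}{\langle n(z),z\rangle}\le1 .
\]
The last inequality says only that $\nabla\varphi(z)\in K$ lies below the supporting hyperplane at $z$. No rounding of $K$ and no isoperimetric estimate enters.

\paragraph{Lipschitz densities.}
For general $f$ we cut each segment into overlapping pieces of length at most $2/L$, on which rejection sampling is cheap. Only the top piece takes part in exchanges. We split the displacement $\nabla\varphi(\theta)-\theta$ among the pieces with a partition of unity, and convexity of $f$ gives the first-order terms the right sign. The second-order error is proportional to $L^2W_2^2(\rho,\pi)/\kappa$. A transport--entropy inequality absorbs it once $\kappa$ is of order $1+L^2R^2$ (Lemma \ref{lem_contraction}).

\paragraph{Bounding the number of operations.}
Changing a coordinate takes time nearly proportional to the size of its column of $A$. The index $j$ is uniform, but away from equilibrium $l$ need not be, and it might favor dense columns. However, a coordinate that is lowered repeatedly becomes tiny, and a tiny coordinate is rarely chosen. A potential function turns this into a bound for each column separately (Lemma \ref{lem_release}).

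\section{Preliminaries needed for the proof}

Throughout, $K$ is a down-closed convex body, $\sigma$ is surface measure on $\partial K$, and $W_2$ is the Euclidean quadratic Wasserstein distance. We identify distributions with their densities. Let $S$ be the set of points of $\partial K$ that have positive coordinates and a unique outer unit normal.

\begin{lemma}\label{lem_area}
For $z\in S$ we have $n(z)\ge0$, and $\langle n(z),y\rangle\le\langle n(z),z\rangle$ for all $y\in K$. If $n_j(z)>0$, the line through $z$ in direction $e_j$ meets $K$ in $\{z-se_j:0\le s\le z_j\}$. For each $j$ and each measurable $g\ge0$,
\[
\int_Kg(\theta)\,d\theta=\int_Sn_j(z)\int_0^{z_j}g(z-se_j)\,ds\,d\sigma(z).
\]
\end{lemma}

\begin{proof}
The inequality defines an outer normal. Applying it to $y=z-z_je_j$ gives $n_j(z)\ge0$, and it excludes points above $z$ when $n_j(z)>0$. The projection of $\partial K$ along $e_j$ has Jacobian $|n_j|$. By the area formula, almost every line in direction $e_j$ that meets $K$ leaves it at a point with a unique normal and $n_j>0$. Such a point lies in $S$, since if its $l$th coordinate vanished its normal would be $-e_l$. The identity now follows from Fubini's theorem and the area formula.
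\end{proof}

\noindent
We use the following form of the theorems of Brenier and McCann.

\begin{lemma}[\cite{Bre,McC}; see {\cite[Theorems 2.12 and 4.8]{Vil}}]\label{lem_brenier}
Let $\rho,\pi$ be probability densities on $K$. There is a convex function $\varphi:\R^d\to\R$, all of whose subgradients lie in $K$, such that $\nabla\varphi$ pushes $\rho$ forward to $\pi$ and $\E_\rho\|\nabla\varphi(\theta)-\theta\|_2^2=W_2^2(\rho,\pi)$. For $\rho$-almost every $\theta$,
\begin{equation}\label{eq_MA}
\rho(\theta)=\pi(\nabla\varphi(\theta))\det\nabla^2\varphi(\theta),
\end{equation}
where $\nabla^2\varphi$ is the Hessian in the sense of Alexandrov.
\end{lemma}

\noindent
The condition on subgradients holds because $\varphi$ can be taken to be a supremum of affine functions with slopes in the compact convex set $K$. We assume no further regularity. The symbols $\partial_j\varphi$, $\partial_{jj}\varphi$ and $\partial_jf$ denote pointwise derivatives along lines in direction $e_j$. They exist almost everywhere on every such line, and they agree almost everywhere in $K$ with the entries of $\nabla\varphi$, $\nabla^2\varphi$ and $\nabla f$.

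The next standard fact is needed only for non-constant $f$.

\begin{lemma}\label{lem_talagrand}
If $\pi$ is a log-concave density supported in a ball of radius $R$, then $W_2^2(\rho,\pi)\le4R^2\,\KL(\rho\|\pi)$ for every $\rho$.
\end{lemma}

\begin{proof}
Say that a measure satisfies $\mathrm{LSI}(c)$ if $\mathrm{Ent}(g^2)\le2c\,\E\|\nabla g\|_2^2$ for all smooth $g$. Let $x_0$ be the center of the ball. The measure proportional to $\pi(x)e^{-\|x-x_0\|_2^2/(2R^2)}$ is $R^{-2}$-strongly log-concave, so it satisfies $\mathrm{LSI}(R^2)$ by the Bakry--\'Emery criterion. The added potential has oscillation at most $\frac12$, so $\pi$ satisfies $\mathrm{LSI}(\sqrt e\,R^2)$ by the Holley--Stroock lemma. By the Otto--Villani theorem, $\mathrm{LSI}(c)$ implies $W_2^2\le2c\,\KL$. See \cite[Chapters 5 and 9]{BGL} for these three results.
\end{proof}

\section{Proof of the main result}

We begin with a lower bound on the entropy lost in conditional resampling (Lemma \ref{lem_test}) and an inequality along a single segment (Lemma \ref{lem_line}). Together they give Theorem \ref{thm_exchange} and its extension to Lipschitz $f$ (Lemma \ref{lem_contraction}). We then bound how often each coordinate is lowered (Lemma \ref{lem_release}) and prove Theorem \ref{thm_main}.

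\begin{lemma}\label{lem_test}
Let $\mu,\nu$ be probability measures on a standard Borel space with $\KL(\nu\|\mu)<\infty$, and let $B$ be a measurable map on that space. Let $\nu'$ be the law obtained by drawing a point from $\nu$ and resampling it from the conditional law of $\mu$ given $B$. If $G\ge0$ and $\E_\mu[G\mid B]\le1$, then $\E_\nu\log G$ is defined in $[-\infty,\infty)$, and
\[
\KL(\nu'\|\mu)\le\KL(\nu\|\mu)-\E_\nu\log G .
\]
\end{lemma}

\begin{proof}
Let $r=d\nu/d\mu$ and $\bar r=\E_\mu[r\mid B]=d\nu'/d\mu$. Both are positive $\nu$-almost surely. We have $\E_\nu\log r=\KL(\nu\|\mu)$ and $\E_\nu\log\bar r=\KL(\nu'\|\mu)$, and the latter is finite by Jensen's inequality. Now
\[
\log G+\log\bar r-\log r\le G\bar r/r-1,
\]
and the $\nu$-mean of the right side is at most $\E_\mu[G\bar r]-1\le\E_\mu\bar r-1=0$.
\end{proof}

\begin{lemma}\label{lem_line}
Let $\varphi$ be as in Lemma \ref{lem_brenier}, and put $\Delta_j(\theta)=\partial_j\varphi(\theta)-\theta_j$. Let $z\in S$, and let $y$ be any subgradient of $\varphi$ at $z$. For every $j$ and every nonnegative Lipschitz function $w$ on the segment $I=\{z-se_j:0\le s\le z_j\}$,
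\[
\int_I\big(w\,(\partial_{jj}\varphi-1)+\Delta_j\,\partial_jw\big)\le w(z)\,(y_j-z_j).
\]
\end{lemma}

\begin{proof}
Parametrize $I$ by its $j$th coordinate $t\in[0,z_j]$, and let $\tau(t)$ be the right derivative of $\varphi$ along the line. The function $\tau$ is nondecreasing. We have $\tau(0+)\ge0$, because all subgradients lie in $K\subset\R^d_{\ge0}$. We have $\tau(z_j-)\le y_j$, because $y$ is a subgradient at $z$. The measure $d\tau$ is the sum of $\partial_{jj}\varphi\,dt$ and a nonnegative singular part. Since $w\ge0$, the integral is at most
\[
\int_{(0,z_j)}d\big(w(t)(\tau(t)-t)\big)=w(z_j)\big(\tau(z_j-)-z_j\big)-w(0)\,\tau(0+)\le w(z_j)(y_j-z_j).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_exchange}]
Let $\mu$ and $\nu$ be the products of $\pi$ and $\rho$, respectively, with the uniform law on $[d]$. Let $B(\theta,j)$ be the boundary point $z$ reached from $\theta$ in direction $e_j$, and write $\theta=z-se_j$. By Lemma \ref{lem_area}, $z\in S$ almost surely, and the conditional density of $(j,s)$ under $\mu$ given $z$ is $n_j(z)/\langle n(z),z\rangle$ on $0\le s\le z_j$. So the exchange step resamples from this conditional law and then discards the index.

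Take $\varphi$ from Lemma \ref{lem_brenier} and $G(\theta,j)=\partial_{jj}\varphi(\theta)\ge0$. Fix $z\in S$ and a subgradient $y\in K$ of $\varphi$ at $z$. Lemma \ref{lem_line} with $w\equiv1$, followed by Lemma \ref{lem_area}, gives
\[
\E_\mu[G\mid B=z]=\frac{\sum_jn_j(z)\int_0^{z_j}\partial_{jj}\varphi(z-se_j)\,ds}{\langle n(z),z\rangle}\le\frac{\langle n(z),y\rangle}{\langle n(z),z\rangle}\le1 .
\]
Since $\pi$ is constant on $K$, Hadamard's inequality and \eqref{eq_MA} give
\[
\E_\nu\log G=\frac1d\,\E_\rho\sum_j\log\partial_{jj}\varphi\ge\frac1d\,\E_\rho\log\det\nabla^2\varphi=\frac1d\,\KL(\rho\|\pi).
\]
We have $\KL(\nu\|\mu)=\KL(\rho\|\pi)$, and discarding the index cannot increase relative entropy. Lemma \ref{lem_test} completes the proof.
\end{proof}

In the next two lemmas, $K$ is any down-closed convex body in a ball of radius $R$, the function $f$ is convex and $L$-Lipschitz, and $\pi\propto e^{-f}$. The parameters are those given after Algorithm \ref{alg}.

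\begin{lemma}\label{lem_contraction}
Let $P$ be one step of Algorithm \ref{alg}. If $\KL(\rho\|\pi)<\infty$, then
\[
\KL(\rho P\,\|\,\pi)\le\Big(1-\frac1{4d\kappa}\Big)\KL(\rho\,\|\,\pi).
\]
\end{lemma}

\begin{proof}
Let $\mu$ and $\nu$ be the products of $\pi$ and $\rho$ with the uniform law of $(j,p)\in[d]\times\{0,1\}$. Define $s,z,k$ from $(\theta,j,p)$ as in the algorithm; note that $k\ge0$ and that $k$ determines $p$. Put
\[
B=(z,0)\quad\text{if }k=0,\qquad B=(z,k,j)\quad\text{if }k\ge1 .
\]
By Lemma \ref{lem_area}, in the variables $(z,j,s,p)$ the density of $\mu$ is proportional to $n_j(z)e^{-f(z-se_j)}$ on $0\le s\le z_j$. Hence the inner loop of the algorithm samples the new index and depth from the conditional law of $\mu$ given $B$.

\emph{The test function.}
Let $\chi_k(s)=\max(0,1-|s/\eta-k|)$. This function vanishes outside $((k-1)\eta,(k+1)\eta)$ and satisfies $|\chi_k'|\le L$. Also $\chi_0(0)=1$, and $\chi_k(0)=0$ for $k\ge1$. For almost every $s\ge0$, the two values of $k$ that correspond to $p=0$ and $p=1$ satisfy
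\begin{equation}\label{eq_unity}
\sum_p\chi_k(s)=1,\qquad\sum_p\chi_k'(s)=0 .
\end{equation}
Take $\varphi$ from Lemma \ref{lem_brenier} and $\Delta=\nabla\varphi(\theta)-\theta$. Define the following functions of $(\theta,j,p)$:
\[
\chi=\chi_k(s),\qquad h=\partial_{jj}\varphi(\theta),\qquad a=-\Delta_j\big(\chi_k'(s)+\chi_k(s)\,\partial_jf(\theta)\big),\qquad G=1+\frac{\chi(h-1)+a}{\kappa}.
\]
Since $|\Delta_j|\le2R$, we have $|a|\le2L|\Delta_j|\le4LR\le(\kappa-1)/2$. The identity
\begin{equation}\label{eq_convex}
G=\frac\chi\kappa\,h+\Big(1-\frac\chi\kappa\Big)\Big(1+\frac a{\kappa-\chi}\Big)
\end{equation}
then shows that $G>0$.

\emph{Its conditional mean.}
Fix $z\in S$, a subgradient $y\in K$ of $\varphi$ at $z$, and $k\ge0$. On the segment below $z$ in direction $e_j$, let $w(z-se_j)=\chi_k(s)e^{-f(z-se_j)}$. The integrand in Lemma \ref{lem_line} equals $\kappa(G-1)e^{-f}$ on the piece indexed by $k$, and it vanishes on the rest of the segment.

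If $k\ge1$, then $w(z)=0$, so the integral is nonpositive. If $k=0$, we multiply the inequality of Lemma \ref{lem_line} by $n_j(z)$ and sum over $j$. This gives the upper bound $e^{-f(z)}\langle n(z),y-z\rangle\le0$. In both cases $\E_\mu[G\mid B]\le1$.

\emph{Its logarithm.}
Apply concavity of the logarithm to \eqref{eq_convex}, and use $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$. Wherever $h>0$, which holds $\nu$-almost surely by \eqref{eq_MA},
\[
\kappa\log G\ge\chi\log h+a-\frac{a^2}{\kappa-\chi}\ge\chi\log h+a-\frac{4L^2\Delta_j^2}{\kappa-1}.
\]
Sum over $p$ using \eqref{eq_unity}, and then over $j$:
\[
\kappa\sum_{j,p}\log G\ge\sum_j\log\partial_{jj}\varphi-\langle\nabla f(\theta),\Delta\rangle-\frac{8L^2}{\kappa-1}\|\Delta\|_2^2 .
\]
By Hadamard's inequality, convexity of $f$, and \eqref{eq_MA},
\[
\sum_j\log\partial_{jj}\varphi-\langle\nabla f(\theta),\Delta\rangle\ge\log\det\nabla^2\varphi+f(\theta)-f(\nabla\varphi(\theta))=\log\frac{\rho(\theta)}{\pi(\theta)} .
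\]
Take the mean under $\rho$ and apply Lemma \ref{lem_talagrand}:
\[
2d\kappa\,\E_\nu\log G\ge\KL(\rho\|\pi)-\frac{8L^2}{\kappa-1}W_2^2(\rho,\pi)\ge\Big(1-\frac{32L^2R^2}{\kappa-1}\Big)\KL(\rho\|\pi)\ge\frac12\KL(\rho\|\pi).
\]
The claim follows from Lemma \ref{lem_test} after discarding $(j,p)$.
\end{proof}

Call a step a \emph{release of coordinate $q$} if $k=0$ and the accepted proposal has $l=q$.

\begin{lemma}\label{lem_release}
For each $q\in[d]$, the expected number of releases of $q$ in Algorithm \ref{alg} is $O((T/d)\log T)$.
\end{lemma}

\begin{proof}
Put $\gamma=T^{-2}$ and $\ell_j=\min(z_j,\eta)$. Since $0\in K$, every coordinate of a point of $K$ is at most $2R$. By the choice of $T$, we have $T/d\ge1+2LR$. Call a release of $q$ \emph{small} if $z_q<2\gamma u_q$, and \emph{large} otherwise.

\emph{Small releases.}
Condition on $z$ and on $k=0$. The function $f$ varies by at most $2$ over the possible proposals. So the accepted index is $q$ with probability at most $e^2n_q\ell_q/\sum_jn_j\ell_j$, where $n=n(z)$. We have $\ell_j\ge z_j/(1+2LR)$ for all $j$. Also $n_qu_q\le\langle n,z\rangle$, because $u_qe_q\in K$. If $z_q<2\gamma u_q$, the probability is therefore at most $2e^2\gamma(1+2LR)\le2e^2/T$. The expected number of small releases is thus at most $2e^2$.

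\emph{Large releases.}
View a step with $k=0$ as two stages, $\theta\to z$ and $z\to y$. Track the potential
\[
\Phi=\frac{x}{\eta}+\log_2\max\Big(1,\frac{x}{\gamma u_q}\Big),
\]
where $x\in[0,u_q]$ is the current value of coordinate $q$. Then $0\le\Phi\le2LR+2\log_2T$. Coordinate $q$ can increase only in a step with $j=q$, and then by at most $2\eta$. So the expected total increase of $\Phi$ is at most $(T/d)(2+2\log_2T)$.

Condition on $z$ and on the step being a large release of $q$. The accepted depth $t\in[0,\ell_q]$ has a density whose values differ by a factor of at most $e$. Hence $t\ge\ell_q/2$ with probability at least $1/(1+e)>\frac14$. On this event there are two cases. If $\ell_q=\eta$, the first term of $\Phi$ drops by at least $\frac12$ in the second stage. If $\ell_q=z_q$, the second term drops by at least $1$. So each large release lowers $\Phi$ by at least $\frac18$ in expectation. Since $\Phi\ge0$, the expected number of large releases is at most
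\[
8\big(2LR+2\log_2T+(T/d)(2+2\log_2T)\big)=O((T/d)\log T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
\textbf{Bounding the runtime.}
Discard the zero rows of $A$. Let $c_q$ be the number of non-zero entries in column $q$; it is positive because $K$ is bounded. Store $A$ by columns and maintain the slacks $b-A\theta$. For each row $i$, maintain a balanced binary tree with one leaf of weight $A_{iq}\min(\theta_q,\eta)$ for each non-zero entry. Each internal node holds the total weight below it. Building these structures and drawing the initial point take $O(\nnz(A))$ operations. The remaining costs are as follows.
\begin{itemize}
\item Finding $s$ and a tight row takes $O(c_j)$ operations.
\item Changing coordinate $q$ takes $O(c_q\log2d)$ operations, to update the slacks and the trees.
\item When $k=0$ we first set coordinate $j$ to $z_j$. A proposal is then drawn by descending the tree of the tight row. Each trial of the inner loop takes $O(\log2d+T_f)$ operations, and only the accepted proposal is written into the trees.
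\end{itemize}
The index $j$ is uniform, so its expected cost over the whole run is $O((T/d)\,\nnz(A)\log2d)$. By Lemma \ref{lem_release}, the expected cost of all releases is $O((T/d)\log T\cdot\sum_qc_q\log2d)$. There are $O(T)$ trials in expectation. The total is
\[
O\big((T/d)\,\nnz(A)\log(2d)\log T+T\,T_f\big).
\]
This is the stated bound, since $T/d=O((1+L^2R^2)\Lambda)$ and $\log T=O(\Lambda)$.

\textbf{Bounding the total variation distance.}
Let $\rho_t$ be the law of $\theta$ after $t$ steps. By \eqref{eq_boxes}, $\rho_0\le d^de^{\max f-\min f}\pi$, and $\max f-\min f\le2LR\sqrt d$. Hence $\KL(\rho_0\|\pi)\le H$. Lemma \ref{lem_contraction} shows inductively that every $\rho_t$ has finite relative entropy. In particular it has a density, so by Lemma \ref{lem_area} the normal $n(z)$ is almost surely unique in every step. Finally,
\[
\KL(\rho_T\|\pi)\le He^{-T/(4d\kappa)}\le\delta^2,
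\]
and Pinsker's inequality gives $\|\rho_T-\pi\|_{\mathrm{TV}}\le\delta$.
\end{proof}

\section{Conclusion}

A uniform sample from a packing polytope can be drawn in nearly the time needed to read its constraints. A Lipschitz log-density adds only a factor $1+L^2R^2$ and the cost of its evaluations. The speedup comes from a change of Markov chain: the blocking constraint chooses the next coordinate to move, and no barrier Hessian is formed.

The proof uses down-closedness to ensure that every coordinate segment ends on its own hyperplane $\theta_j=0$. By the lower bound of \cite{Vem}, Theorem \ref{thm_oracle} cannot extend to all convex bodies. We do not know whether Theorem \ref{thm_main} extends to further explicit families, such as transportation and flow polytopes. It would also be interesting to reduce the factor $L^2R^2$ to $LR$, which would parallel the $1/\eps$ dependence of packing solvers \cite{AO}.

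\appendix

\section{Sampling with a membership oracle}

We prove Theorem \ref{thm_oracle}. Estimating the whole normal would take $d$ queries per step. Because its entries are nonnegative, the index $l$ can instead be found by binary search over partial sums, which are directional derivatives. As in \cite{LSV}, a small random perturbation makes finite differences accurate.

\paragraph{Normalization.}
Estimate each $u_j$ within a factor of two using $O(\log\log(4R/r))$ queries, and rescale so that $1\le u_j\le2$. For $y\ge0$ let $\|y\|=\min\{t\ge0:y\in tK\}$. This gauge is convex, homogeneous and nondecreasing in each coordinate, and $\frac12\|y\|_\infty\le\|y\|\le\|y\|_1$. Let $\pi$ be uniform on $K$, and let $\mu\propto e^{-\|y\|}$ on $\R^d_{\ge0}$. For a large absolute constant $C$, set
\[
T=\big\lceil d\log(4d\log(2d)/\delta^2)\big\rceil,\qquad N=CdT/\delta,\qquad \alpha=N^{-3},\qquad\beta=N^{-9},\qquad\eps=N^{-12}.
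\]

\paragraph{An ideal process.}
Start with $\theta$ uniform on $[0,1/d]^d$. One round has four parts.
\begin{enumerate}
\item[(a)] Set $y'=g\theta$, where $g$ is a $\mathrm{Gamma}(d+1,1)$ variable.
\item[(b)] Propose $y_i=y_i'e^{\xi_i}$, with $\xi$ uniform on $[-\alpha,\alpha]^d$. Accept with probability $\min(1,e^{\sum_i\xi_i+\|y'\|-\|y\|})$, and otherwise set $y=y'$.
\item[(c)] Set $t=\|y\|+E$, where $E$ is a standard exponential variable.
\item[(d)] Make an exchange step from $y$ in the body $tK$. Divide the result by $t$ to get the new $\theta$.
\end{enumerate}
After $T$ rounds, perform (a)--(c) once more and output $y/t$.

Under the density proportional to $e^{-t}\mathbf 1[\|y\|\le t]$, we have $y\sim\mu$, while $y/t\sim\pi$ is independent of $t\sim\mathrm{Gamma}(d+1,1)$. So (a) maps $\pi$ to $\mu$, the Metropolis step (b) preserves $\mu$, and (c) followed by division by $t$ maps $\mu$ to $\pi$. None of these increases relative entropy, and the initial law is at most $(2d)^d\pi$. By Theorem \ref{thm_exchange} and Pinsker's inequality, the output is within $\delta/2$ of $\pi$. Moreover, in every round the law of $y$ is at most $(2d)^d\mu$.

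Call a round \emph{regular} if (b) accepts, $\min_iy_i\ge e^{-N}$, $\|y\|\le N$ and $E\le N$. The rejection probability in (b) is at most $d\alpha+2\alpha\,\E g=O(d\alpha)$. Under $\mu$, the variable $\|y\|$ has law $\mathrm{Gamma}(d,1)$, so $\mu(\|y\|>N)\le2^de^{-N/2}$. The normalizing constant of $\mu$ is $d!\,\mathrm{vol}(K)\ge1$, so $\mu(y_i<e^{-N})\le2^dd!\,e^{-N}$. Since $N\ge Cd^2$, each round is regular with probability $1-O(1/N)$.

\paragraph{The implementation.}
Always accept in (b). Compute $\|y\|$ in (c) and $z_j$ in (d) within a factor $e^{\pm\eps}$, by bisecting their logarithms over $[-2N,2N]$. Each takes $O(\log N)$ queries, and the range suffices in a regular round.

To choose $l$, let $\phi(w)=\log\|(e^{w_1},\dots,e^{w_d})\|$. This function is nondecreasing and $1$-Lipschitz in $\ell_\infty$. It is convex, because $\|\sqrt{xy}\|\le\sqrt{\|x\|\,\|y\|}$ by monotonicity and the AM--GM inequality. With $v_k=e_1+\dots+e_k$, put
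\[
Q_k(w)=\langle\nabla\phi(w),v_k\rangle,\qquad D_k(w)=\frac{\phi(w+\beta v_k)-\phi(w)}{\beta}\in[0,1].
\]
Let $w=\log z$, taken coordinatewise. The ideal index $l$ is the least $k$ with $U\le Q_k(w)$, where $U$ is uniform on $[0,1]$, and binary search finds it. The implementation runs this search with $Q_k(w)$ replaced by an estimate $\tilde D_k$ of $D_k(w)$. The estimate uses two evaluations of $\phi$ to accuracy $\eps$, at the approximate value of $w$, so $|\tilde D_k-D_k(w)|\le4\eps/\beta$. A round takes $O(\log(2d)\log N)$ queries, and the total is $O(d\log^3(d/\delta))$.

\paragraph{The finite differences are accurate.}
In the ideal process, condition on $y'$ and on the raised index $j$. The proposed values $(\log y_i)_{i\ne j}$ are uniform on a cube of side $2\alpha$. Given $y$, let $y^\tau$ be $y$ with its $j$th coordinate replaced by $\tau$. For $\tau\ge y_j$ we have $\Pr[z_j>\tau]=e^{\|y\|-\|y^\tau\|}$. So the density of $w_j$ at $\log\tau$ is at most $\tau\,\partial_\tau\|y^\tau\|\le\|y^\tau\|$.

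In a regular round $\|z\|\le2N$ and $w_j\in[-N,N]$. Hence the law of $w$, restricted to regular rounds, is at most $4N^2$ times the uniform law on a box $\mathcal Q$ whose sides have length at least $2\alpha$. By convexity,
\[
0\le D_k(w)-Q_k(w)\le D_k(w)-D_k(w-\beta v_k).
\]
The mean of the right side over $\mathcal Q$ is the difference between the means of $D_k$ over $\mathcal Q$ and over $\mathcal Q-\beta v_k$. This is at most $d\beta/(2\alpha)$. The probability that a round is regular and some comparison $U\le\tilde D_k$ differs from $U\le Q_k(w)$ is therefore at most
\[
d\Big(\frac{2N^2d\beta}{\alpha}+\frac{4\eps}{\beta}\Big)=O(1/N).
\]

\paragraph{Coupling.}
Suppose that at the start of a round the two processes agree, up to a factor $e^{\pm\eps}$ in one coordinate. Use the same $g$ in both. The proposals in (b) can be coupled to be equal except with probability $\eps/\alpha$. In a regular round, the values of $t$ can then be coupled to be equal except with probability $2\eps N$. In (d) use the same $j$, the same $U$, and the same uniform multiplier for coordinate $l$. Except with probability $O(1/N)$ in total, the new states again agree up to a factor $e^{\pm\eps}$ in coordinate $j$. The two outputs are therefore equal except with probability $O(T/N)\le\delta/2$. This proves the upper bound.

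\paragraph{The lower bound.}
Let $K=\prod_j[0,u_j]$, with $u$ uniform on $\{1,10\}^d$. Given a sample $\theta$, guess $u_j=10$ exactly when $\theta_j>1$. An exact sample gives $d/20$ wrong guesses in expectation. So a sample with error $\frac14$ gives fewer than $d/4$ wrong guesses with probability at least $\frac45-\frac14>\frac12$. For a fixed random seed, an algorithm with $q$ queries has at most $2^q$ outputs. By Hoeffding's inequality, each resulting guess is that accurate for at most an $e^{-d/8}$ fraction of the vectors $u$. Hence $2^qe^{-d/8}\ge\frac12$, and $q=\Omega(d)$. \qed

\section{Volume estimation}

We prove Corollary \ref{cor_volume} using the annealing scheme of Lov\'asz and Vempala \cite{LV}. Rescale so that $1\le u_j\le2$, and put $Z(\lambda)=\int_Ke^{-\lambda\|\theta\|_1}d\theta$.

\paragraph{Sampling the annealed densities.}
Let $\psi(x)=-\lambda^{-1}\log(1-x)$, and let $K_\lambda=\{x\in[0,1)^d:(\psi(x_1),\dots,\psi(x_d))\in K\}$. The function $\psi$ is convex and increasing, so $K_\lambda$ is a down-closed convex body. Applying $\psi$ to each coordinate of a uniform point of $K_\lambda$ gives the density proportional to $e^{-\lambda\|\theta\|_1}$ on $K$. In the membership model, Theorem \ref{thm_oracle} samples it with $\tilde O(d)$ queries.

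If $K$ is a packing polytope, then $K_\lambda$ is defined by $\sum_qA_{iq}\psi(x_q)\le b_i$. Run Algorithm \ref{alg} on $K_\lambda$ with $f\equiv0$, $R=\sqrt d$ and $L=1/R$. Lemmas \ref{lem_contraction} and \ref{lem_release} hold for this body. The depth $s$ is again given in closed form by the slacks, and the leaf weights become $A_{iq}\psi'(x_q)x_q$. So the proof of Theorem \ref{thm_main} gives a cost of $\tilde O(\nnz(A))$ per sample.

\paragraph{The estimator.}
Let $\zeta=d^{-1/2}$ and $\lambda_i=(1+\zeta)^i\eps/(20d)$. Stop at the first index $M$ with $\lambda_M\ge20d/\eps$, so that $M=O(\sqrt d\log(2d/\eps))$. By \eqref{eq_boxes} and Markov's inequality,
\[
e^{-\eps/10}\le\frac{Z(\lambda_0)}{\mathrm{vol}(K)}\le1,\qquad 1-\frac{\eps}{20}\le\lambda_M^d\,Z(\lambda_M)\le1 .
\]
Under the density with parameter $\lambda=\lambda_i$, the variable $Y=e^{-\zeta\lambda\|\theta\|_1}$ has mean $Z(\lambda_{i+1})/Z(\lambda_i)$. The function $\lambda^dZ(\lambda)=\int_{\lambda K}e^{-\|\theta\|_1}d\theta$ is log-concave in $\lambda$ by Pr\'ekopa's theorem. Therefore
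\[
\frac{\E Y^2}{(\E Y)^2}=\frac{Z(\lambda)\,Z((1+2\zeta)\lambda)}{Z((1+\zeta)\lambda)^2}\le\Big(\frac{(1+\zeta)^2}{1+2\zeta}\Big)^d\le e .
\]
Average $O(M/\eps^2)$ independent samples for each $i$, and multiply the $M$ averages. By Chebyshev's inequality, the product estimates $Z(\lambda_M)/Z(\lambda_0)$ to relative error $\eps/4$ with probability at least $\frac9{10}$. This uses $O(M^2/\eps^2)=\tilde O(d/\eps^2)$ samples. Taking the error $\delta$ of each sample to be one tenth of the reciprocal of their number changes the success probability by at most $\frac1{10}$, and costs only logarithmic factors. \qed

\end{document}
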